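\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lra}{\longrightarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Calabi--Yau threefolds fibred over K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which K3 surfaces are the base of a fibration on a Calabi--Yau threefold. They are the supersingular K3 surfaces whose characteristic $p$ and Artin invariant $\sigma$ satisfy $p^{\sigma}\leq 4$. Moreover, we classify all such fibrations up to birational equivalence and construct a flat model in each class.
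\end{abstract}
\maketitle

\section*{Introduction}
Over the complex numbers, the images of a Calabi--Yau variety are severely restricted. Oguiso showed that the base of an elliptic fibration on a simply connected Calabi--Yau threefold is rational \cite{Og93}, and Koll\'ar and Larsen obtained restrictions of this kind in all dimensions \cite{KL09}. A K3 surface is never such a base: its $2$-form would pull back to a non-zero $2$-form, which Hodge symmetry forbids.

In characteristic $p>0$ this argument breaks down. The generic fibre of a fibration can be geometrically non-reduced \cite{Sch10}, and Calabi--Yau threefolds need not lift to characteristic zero \cite{Hir99}, \cite{Sch04}, \cite{Eke03}, \cite{BCCO26}. There are structure theorems under additional hypotheses on the fibres. For example, Baudin, Patakfalvi and Zhang recently proved an isotriviality theorem for smooth families of $K$-trivial varieties that have a fibre with non-zero top rational Witt vector cohomology \cite{BPZ26}. Here we impose no condition on the fibres.

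\begin{definition*}
A \emph{Calabi--Yau threefold} is a smooth projective threefold $Y$ over an algebraically closed field $k$ with $\omega_Y\cong\CO_Y$ and $H^1(Y,\CO_Y)=H^2(Y,\CO_Y)=0$. A \emph{fibration} is a morphism $f\colon Y\to X$ with $f_*\CO_Y=\CO_X$. Two fibrations over $X$ are \emph{equivalent} if their total spaces are birational over $X$.
\end{definition*}

In this article we solve the problem of finding all fibrations of Calabi--Yau threefolds over K3 surfaces, in every characteristic.

\begin{theorem*}[Theorem \ref{main}]
A K3 surface $X$ over $k$ is the base of a fibration on a Calabi--Yau threefold if and only if $k$ has characteristic $p>0$ and $X$ is supersingular of Artin invariant $\sigma$ with $p^{\sigma}\leq4$. If $p^{\sigma}\in\{3,4\}$, the fibration is unique up to equivalence. If $p^{\sigma}=2$, the equivalence classes are parametrized by $k^{\times}$.
\end{theorem*}

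Thus the possible bases are the Fermat quartic in characteristic $3$ and a one-dimensional family of surfaces in characteristic $2$. Each class has a particularly simple representative.

\begin{theorem*}[Theorem \ref{geometry}]
Every equivalence class contains a flat fibration $f\colon Y\to X$ all of whose fibres are multiple rational curves. The threefold $Y$ is simply connected, has $b_2=23$ and $b_3=0$, and does not lift to characteristic zero. If $p^\sigma=2$, then $Y$ carries a non-zero regular $1$-form.
\end{theorem*}

The closest earlier example that we know is Schr\"oer's pencil of Kummer surfaces in characteristic $3$ \cite{Sch04}. By its construction it maps onto a singular Kummer surface, so a dominant rational map to a K3 surface is implicit there. We are not aware of an earlier classification, or of an earlier example of a fibration over a smooth K3 surface.

The proof runs as follows. On a supersingular K3 surface the $2$-form has local primitives whose differences are killed by $\sigma$ applications of the Cartier operator, and $\sigma$ is the least number with this property. This description of $\sigma$ goes back to Nygaard \cite{Nyg80} and to van der Geer and Katsura \cite{GK00}. We derive it from Ogus' characteristic subspaces \cite{Ogu79}, in a way that includes $p=2$. On $Y$ these primitives become closed, and they stay closed under the Cartier operator. This forces $f$ to be inseparable and leads to a foliation on a $\PP^1$-fibration over $X$. The triviality of $\omega_Y$ then bounds $p$ and shows that the foliation has no poles, which in turn bounds $\sigma$. The bound on $p$ is an instance of the known behaviour of canonical divisors under inseparable base change \cite{Tan18}, \cite{PW22}, \cite{JW21}. Quotients by foliations were used to construct Calabi--Yau threefolds by Hirokado \cite{Hir99}.

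\section{Prerequisites and notation}
In this section we collect the results that we use. In characteristic zero there are no fibrations of the kind considered, as we saw above. From now on, $k$ is algebraically closed of characteristic $p>0$, and all differentials are taken over $k$.

\subsection{The Cartier operator}
Let $V$ be a smooth variety and let $Z\subset\Omega^1_V$ be the sheaf of closed forms. The Cartier operator $C\colon Z\to\Omega^1_V$ is surjective, and its kernel is the sheaf of locally exact forms. It commutes with pullback, fixes logarithmic forms and satisfies $C(u^p\nu)=uC(\nu)$. We set
\[
B_0=0,\qquad B_{n+1}=C^{-1}(B_n)\subset Z .
\]
There are exact sequences
\begin{equation}\label{Bseq}
0\to\CO_V\xrightarrow{F}\CO_V\xrightarrow{d}B_1\to0,\qquad
0\to B_1\to B_{n+1}\xrightarrow{C}B_n\to0,
\end{equation}
and $C$ induces an isomorphism $Z/B_{n+1}\cong\Omega^1_V/B_n$. All these sheaves are coherent modules via powers of Frobenius, so the surjections above are surjective on sections over affine open sets. We refer to \cite[Chapter 0.2]{Ill79}.

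\subsection{Foliations}
Let $V$ be smooth and let $\CF\subset T_V$ be a line subbundle that is closed under $p$-th powers. The functions killed by $\CF$ define a smooth variety $V/\CF$ and a finite flat purely inseparable morphism $\pi\colon V\to V/\CF$ of degree $p$. We have
\begin{equation}\label{canonical}
\omega_V\cong\pi^*\omega_{V/\CF}\otimes\CF^{\otimes(p-1)},
\end{equation}
see \cite[Sections 2 and 3]{Eke87}.

\subsection{Supersingular K3 surfaces}
Throughout, $X$ is a K3 surface with function field $K$, and $\omega$ is a fixed non-zero regular $2$-form on $X$. We have $H^0(X,\Omega^1_X)=0$ \cite{RS76}. By \emph{coordinates} on an open set $U\subset X$ we mean regular functions $x,y$ such that $dx,dy$ is a basis of $\Omega^1_U$. Partial derivatives are written as subscripts.

The surface $X$ is \emph{supersingular} if $H^2_{\mathrm{crys}}(X/W)$ has no slope less than $1$. By the Tate conjecture \cite{Cha13}, \cite{MP15}, \cite{KMP16}, the lattice $N=\mathrm{NS}(X)$ then has rank $22$. Further, $N^{\vee}/N\cong(\mathbb Z/p)^{2\sigma}$, where $1\leq\sigma\leq10$ is the \emph{Artin invariant} \cite{Art74}, \cite[Chapter 17]{Huy16}. We need one case of Ogus' Torelli theorem.

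\begin{theorem}[{\cite[Corollary 7.14]{Ogu79}}]\label{ogus}
For odd $p$ there is, up to isomorphism, only one supersingular K3 surface over $k$ with $\sigma=1$.
\end{theorem}

\section{Primitives of the $2$-form}
In this section we express the Artin invariant in terms of differential forms.

\begin{definition}
A \emph{primitive of level $n$} is a section $\eta\in H^0(X,\Omega^1_X/B_n)$ with $d\eta=\omega$. It is \emph{strict} if it is not the image of a primitive of level $n-1$.
\end{definition}

We represent a primitive by regular forms $\eta_\alpha$ on affine open sets $U_\alpha$ that cover $X$ and carry coordinates. Thus $d\eta_\alpha=\omega$ and $\eta_\alpha-\eta_\beta\in B_n$.

\begin{proposition}\label{level}
Let $X$ be supersingular of Artin invariant $\sigma$. A primitive of level $n$ exists if and only if $n\geq\sigma$.
\end{proposition}
\begin{proof}
Let $i,C\colon H^1(X,Z)\to H^1(X,\Omega^1_X)$ be induced by the inclusion and by the Cartier operator. The kernel of $i$ is identified with $H^0(X,d\Omega^1_X)\subset k\omega$ by a boundary map $\partial$. Let $c\colon N\otimes k\to H^1(X,Z)$ be the Chern class map and put $\psi=\mathrm{id}_N\otimes F_k^{-1}$. Then
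\begin{equation}\label{chern}
C\circ c=i\circ c\circ\psi .
\end{equation}

\emph{Step 1: The characteristic subspace.}
Put $G=\ker c$. Since $H^1(X,\CO_X)=0$, the group $H^1(X,Z)$ injects into $H^2_{\mathrm{dR}}(X)=H/pH$, where $H=H^2_{\mathrm{crys}}(X/W)$. The lattice $H$ is self-dual and lies between $N\otimes W$ and $N^\vee\otimes W$. Hence $G=pH/(pN\otimes W)$ is a $\sigma$-dimensional subspace of
\[
N_0\otimes k,\qquad N_0=pN^\vee/pN,
\]
and it is its own orthogonal complement for the discriminant pairing.

The \'etale exact sequence $0\to\CO_X^\times/\CO_X^{\times p}\to Z\to\Omega^1_X\to0$ and the vanishing of $H^0(X,\Omega^1_X)$ show that $c$ is injective on $N/pN$. A $\psi$-stable subspace is defined over $\mathbb F_p$. So $G$ contains no non-zero $\psi$-stable subspace. By taking orthogonal complements, it is contained in no proper $\psi$-stable subspace of $N_0\otimes k$.

By \eqref{chern}, $c(\psi G)\subset\ker i$. Thus $G\cap\psi^{-1}G$ has codimension at most one in $G$, and there is a non-zero vector $e\in\bigcap_{j=0}^{\sigma-1}\psi^{-j}G$. Write $e_j=\psi^je$. By the previous paragraph, $e_0,\dots,e_{\sigma-1}$ is a basis of $G$ and $e_0,\dots,e_{2\sigma-1}$ is a basis of $N_0\otimes k$. The vectors $v_j=c(e_{\sigma+j-1})$ for $1\leq j\leq\sigma$ are therefore independent, and \eqref{chern} gives
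\begin{equation}\label{chain}
iv_1=0,\qquad Cv_j=iv_{j+1}\quad(j<\sigma),\qquad
Cv_\sigma\in\langle Cv_1,\dots,Cv_{\sigma-1}\rangle .
\end{equation}
In particular $\omega$ is locally exact and $\ker i=kv_1=k\,\partial\omega$.

\emph{Step 2: The obstruction.}
Let $I_n$ be the image of $H^1(X,B_n)$ in $H^1(X,Z)$. A primitive of level $n$ exists if and only if $\partial\omega$ vanishes in $H^1(X,Z/B_n)$, that is, if and only if $v_1\in I_n$. From $Z/B_n\cong\Omega^1_X/B_{n-1}$ we get
\[
I_0=0,\qquad I_n=C^{-1}(iI_{n-1}).
\]
Put $A_j=v_j+\langle v_1,\dots,v_{j-1}\rangle$. For $j<\sigma$ and $n\geq1$, it follows from \eqref{chain} that $A_j$ meets $I_n$ if and only if $A_{j+1}$ meets $I_{n-1}$. If $n<\sigma$, then $A_{n+1}$ does not meet $I_0$, so $v_1\notin I_n$. On the other hand, $A_\sigma$ meets $I_1=\ker C$ by \eqref{chain}, so $v_1\in I_\sigma$.
\end{proof}

\begin{corollary}\label{count}
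There is exactly one primitive of level $\sigma$, and it is strict. The primitives of level $\sigma+1$ form an affine line, and all but one of them are strict.
\end{corollary}
\begin{proof}
The kernel of $d$ on $H^0(X,\Omega^1_X/B_n)$ is isomorphic to $H^0(X,\Omega^1_X/B_{n-1})$ via $C$. By induction and Proposition \ref{level}, the space $H^0(X,\Omega^1_X/B_n)$ is zero for $n<\sigma$ and one-dimensional for $n=\sigma$. Both assertions follow.
\end{proof}

\section{Auxiliary fields and $\PP^1$-fibrations}
In this section we introduce the objects that occur both in the classification and in the construction.

\subsection{Extensions that kill $\omega$}
Let $L/K$ be a finitely generated extension such that $K$ is algebraically closed in $L$ and $\omega$ vanishes in $\Omega^2_L$. Put $L_1=KL^p$ and choose coordinates $x,y$ on an open subset of $X$.

As $x\notin K^p$, we have $x\notin L^p$. For $u\in L$, the form $u\,dx$ is closed if and only if $u\in L^p(x)$. Since $dx\wedge dy=0$, we conclude that $L_1=L^p(x)$. Let $\delta$ be the derivation $d/dx$ of $L_1$ over $L^p$, and put $w=\delta y$. Then $\delta^p=0$, and for $u\in L_1$ we have in $\Omega^1_L$
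\begin{equation}\label{cartier}
du=\delta u\cdot dx,\qquad C(u\,dx)=(-\delta^{p-1}u)^{1/p}\,dx .
\end{equation}

For $p=2$ and a rational form $\nu=a\,dx+b\,dy$ on $X$, we define a quadratic form on vector fields by $q_\nu(v)=v(\nu(v))+\nu(v^2)$. In coordinates,
\[
q_\nu=a_x\,dx^2+(a_y+b_x)\,dx\,dy+b_y\,dy^2 .
\]
If $\nu$ is closed on $X$, then $q_\nu=(C\nu)^2$.

\begin{lemma}\label{field}
Let $\nu=a\,dx+b\,dy\in\Omega^1_K$ and put $h=b_x-a_y$. The image of $\nu$ in $\Omega^1_L$ is closed. Write $C\nu=\lambda\,dx$ in $\Omega^1_L$.
\begin{enumerate}
\item The element $w$ is transcendental over $K$. In particular $\Omega^1_K\to\Omega^1_L$ is injective.
\item If $p=2$, then $\lambda^2=a_x+hw+b_yw^2$. In particular, $\lambda=0$ only if $\nu$ is exact in $\Omega^1_K$.
\item If $p=3$, then
\[
\lambda^3=h\,\delta w-\left(a_{xx}+(2a_{xy}+b_{xx})w+(a_{yy}+2b_{xy})w^2+b_{yy}w^3\right).
\]
\end{enumerate}
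\end{lemma}
\begin{proof}
The image of $\nu$ is $(a+bw)dx$, which is closed. If $w$ were algebraic over $K$, it would lie in $K$. Then $\delta$ would restrict to a derivation of $K$ with $\delta^p=0$, whose kernel has index $p$. As $[K:K^p]=p^2$, some element of $K\setminus K^p$ would lie in $L^p$, which is impossible. This proves (1).

The formulas in (2) and (3) follow from \eqref{cartier} with $u=a+bw$, using $\delta^{p-1}w=\delta^py=0$. If $p=2$ and $\lambda=0$, then $q_\nu=0$ by (1), so $\nu$ is closed on $X$ and killed by $C$.
\end{proof}

\subsection{The variety $P$}\label{P}
Let $p\in\{2,3\}$ and let $\eta$ be a primitive of any level. Projective bundles parametrize quotients.

For $p=3$ we put $\CE=\Omega^1_X$ and $P=\PP(\CE)$. For $p=2$ we define an extension
\begin{equation}\label{extension}
0\lra\Omega^1_X\lra\CE\lra\CO_X\lra0
\end{equation}
by local splittings $s_\alpha$ with $s_\alpha-s_\beta=C(\eta_\alpha-\eta_\beta)$. The sections $s_\alpha^2+q_{\eta_\alpha}$ of $\mathrm{Sym}^2\CE$ glue, and we let $P\subset\PP(\CE)$ be their zero scheme. The coefficient of $dx\,dy$ in $q_{\eta_\alpha}$ is a unit because $d\eta_\alpha=\omega$. Hence $P$ is a bundle of smooth conics.

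In both cases, let $g\colon P\to X$ be the projection and put $\xi=\CO_P(1)$. The morphism $g$ is smooth with fibres $\PP^1$, the map $g^*\Omega^1_X\to\xi$ is surjective, and, since $\det\CE$ is trivial,
\begin{equation}\label{Pprops}
g_*\xi=\CE,\qquad\omega_P\cong\xi^{\otimes(1-p)} .
\end{equation}
Given coordinates $x,y$ on $U_\alpha$, let $P_x\subset g^{-1}(U_\alpha)$ be the open set on which $dx$ generates $\xi$. Since $x$ and $y$ may be interchanged, these charts cover $P$. On $P_x$ we have the regular function $w=dy/dx$ and, for $p=2$, the regular function $\lambda=s_\alpha/dx$.

\section{From fibrations to primitives}
We now show that a fibration determines a primitive of small level. The first step works in any dimension.

\begin{proposition}\label{closed}
Let $Y$ be a smooth projective variety with $H^1(\CO_Y)=H^2(\CO_Y)=0$ and let $f\colon Y\to X$ be surjective.
\begin{enumerate}
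\item Every regular $1$-form on $Y$ is closed, and $H^0(Y,B_1)=0$.
\item The surface $X$ is supersingular.
\item For every primitive $\eta$ and every $j\geq0$, the form $C^j(f^*\eta_\alpha)$ is defined and closed. In particular $f^*\omega=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{Bseq} we have $H^0(Y,B_n)=H^1(Y,B_n)=0$ for all $n$. Therefore $C\colon H^0(Y,Z)\to H^0(Y,\Omega^1_Y)$ is bijective, and (1) follows by comparing dimensions.

We have $H^2(Y,W\CO_Y)=0$, so $H^2_{\mathrm{crys}}(Y/W)$ has no slope less than $1$ \cite[II.3.5]{Ill79}. Pullback along a surjection of smooth projective varieties is injective on rational crystalline cohomology. This proves (2).

Let $\eta$ have level $n$. Since $H^1(Y,B_n)=0$, the section $f^*\eta$ of $\Omega^1_Y/B_n$ lifts to a global $1$-form. So $f^*\eta_\alpha$ is the sum of a global form and a section of $B_n$. By (1), all Cartier iterates of both summands are closed. Finally, primitives exist by (2) and Proposition \ref{level}.
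\end{proof}

For the rest of this section, $f\colon Y\to X$ is a fibration on a Calabi--Yau threefold with function field $L$. Then $K$ is algebraically closed in $L$, and Lemma \ref{field} applies. We fix a primitive $\eta$ of level $\sigma$.

\begin{proposition}\label{regular}
We have $p\in\{2,3\}$, and $L_1$ is the function field of the variety $P$ of Section \ref{P}. On every chart $P_x$, the derivation $\delta=d/dx$ is regular.
\end{proposition}
\begin{proof}
Let $Y'=(Y,\CO_Y^p)$ be the Frobenius twist of $Y$, with function field $L^p$, and let $Y_1$ be its normalization in $L_1$. Then $f$ factors through a morphism $f_1\colon Y_1\to X$. Let $\CF\subset T_{Y_1}$ be the saturated subsheaf spanned generically by $\delta$. Choose an open set $Y_1^\circ$, with complement of codimension at least two, on which $Y_1$ is smooth and $\CF$ is a subbundle. Since $\omega_{Y'}$ is trivial, \eqref{canonical} gives
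\begin{equation}\label{Y1}
\omega_{Y_1^\circ}\cong\CF^{\otimes(p-1)} .
\end{equation}

\emph{Step 1: The generic fibre.}
The generic fibre $\Gamma$ of $f_1$ is a regular projective curve with $H^0(\Gamma,\CO_\Gamma)=K$, so $\deg\omega_\Gamma\geq-2$. The map $\CF\to f_1^*T_X$ sends $\delta$ to $\partial_x+w\partial_y$. On $\Gamma$ it therefore factors through the pullback of $\CO(-1)$ along $w\colon\Gamma\to\PP^1_K$. By \eqref{Y1},
\[
(p-1)\,[L_1:K(w)]\leq-\deg\omega_\Gamma\leq2 .
\]
So $p\leq3$, and $L_1=K(w)$ if $p=3$.

Let $p=2$ and write $C\eta_\alpha=\lambda\,dx$ in $\Omega^1_L$. This form is closed by Proposition \ref{closed}, so $\lambda\in L_1$. By Lemma \ref{field}, $\lambda^2$ is a polynomial in $w$ with non-zero linear term, so $\lambda\notin K(w)$. Hence $L_1=K(w,\lambda)$.

In both cases we obtain $L_1=k(P)$. Sending $dx$ to $dx$ identifies the rational sections of $\xi$ with $L_1dx\subset\Omega^1_L$. This identification extends the natural map on $\Omega^1_K$, and for $p=2$ it sends every $s_\beta$ to $C\eta_\beta$.

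\emph{Step 2: Absence of poles.}
After shrinking $Y_1^\circ$ in codimension two, we have a birational morphism $\varphi\colon Y_1^\circ\to P$ over $X$. Its Jacobian divisor $A\geq0$ satisfies $\omega_{Y_1^\circ}\cong(\varphi^*\omega_P)(A)$. The map $\CF\to f_1^*T_X$ lands in the subbundle $\varphi^*\xi^{-1}$, and so identifies $\CF$ with $(\varphi^*\xi^{-1})(-E)$ for some divisor $E\geq0$. By \eqref{Pprops} and \eqref{Y1},
\[
A+(p-1)E\sim0 .
\]
All regular functions on $Y_1^\circ$ are constant, so $A=E=0$. Thus $\varphi$ is \'etale and birational, hence an open immersion.

Its image meets every prime divisor of $P$. This is clear for divisors dominating $X$, because $\varphi$ is an isomorphism on generic fibres. Any other prime divisor is $g^{-1}(D)$ for an irreducible curve $D\subset X$. Some prime divisor of $Y_1$ dominates $D$, and its image under $\varphi$ must be dense in $g^{-1}(D)$.

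On $P_x$, the vector $\partial_x+w\partial_y$ generates $\xi^{-1}$. Since $E=0$, the derivation $\delta$ generates $\CF$ on $\varphi^{-1}(P_x)$. So $\delta$ is regular on $P_x$ in codimension one, and therefore everywhere on $P_x$.
\end{proof}

From now on we put $m=1$ if $p=3$ and $m=2$ if $p=2$.

\begin{theorem}\label{necessary}
There is a unique primitive $\eta_f$ of level $m$ whose local representatives are killed by $C^m$ in $\Omega^1_L$. It is strict, and it determines $f$ up to equivalence. In particular $\sigma\leq m$.
\end{theorem}
\begin{proof}
\emph{Step 1: Existence.}
Let $s$ be a section of $\xi$ over $g^{-1}(U_\alpha)$, regarded as a closed form in $\Omega^1_L$, and suppose that $Cs$ is closed. We claim that $Cs$ is again such a section. On $P_x$, write $s=u\,dx$ and $Cs=u'dx$. Then $u'\in L_1$ because $Cs$ is closed, and $u'^p=-\delta^{p-1}u$ is regular by Proposition \ref{regular}. So $u'$ is regular. The same applies to $P_y$, and the claim follows.

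By Proposition \ref{closed} and \eqref{Pprops}, we conclude that $C^j\eta_\alpha\in\CE(U_\alpha)$ for all $j$.

If $p=3$, this says that $C\eta_\alpha=\nu_\alpha$ in $\Omega^1_L$ for a regular form $\nu_\alpha$ on $U_\alpha$. Choose a closed form $\zeta_\alpha$ on $U_\alpha$ with $C\zeta_\alpha=\nu_\alpha$.

If $p=2$, it says that $C^2\eta_\alpha=u_\alpha C\eta_\alpha+\nu_\alpha$, with a regular function $u_\alpha$ and a regular form $\nu_\alpha$ on $U_\alpha$. Choose closed forms $\nu'_\alpha$ and $\zeta_\alpha$ on $U_\alpha$ with
\[
C\nu'_\alpha=\nu_\alpha,\qquad C\zeta_\alpha=u_\alpha^2\eta_\alpha+\nu'_\alpha .
\]

In both cases $\eta'_\alpha=\eta_\alpha-\zeta_\alpha$ satisfies $d\eta'_\alpha=\omega$ on $X$ and $C^m\eta'_\alpha=0$ in $\Omega^1_L$. Now let $\zeta$ be a closed regular form on an open subset of $X$ with $C^m\zeta=0$ in $\Omega^1_L$. Applying Lemma \ref{field}(1) for $p=3$, or Lemma \ref{field}(2) for $p=2$, to the form $C\zeta$, we find $\zeta\in B_m$. This shows that the $\eta'_\alpha$ define a primitive $\eta_f$ of level $m$, and also that $\eta_f$ is unique. Proposition \ref{level} gives $\sigma\leq m$.

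\emph{Step 2: Strictness.}
There is no primitive of level $0$, which settles $p=3$. Let $p=2$ and suppose that the $\eta'_\alpha$ can be chosen with differences in $B_1$. Then the forms $C(f^*\eta'_\alpha)$ glue to a global section of $B_1$ on $Y$. It is non-zero by Lemma \ref{field}(2), contrary to Proposition \ref{closed}(1).

\emph{Step 3: Recovering $L$.}
Apply Lemma \ref{field} to $\nu=\eta'_\alpha$, for which $h\neq0$. If $p=3$, then $L_1=K(w)$, and the equation $\lambda=0$ determines $\delta w$. If $p=2$, then $L_1=K(w,\lambda)$ with $\lambda^2=a_x+hw+b_yw^2$, as in the proof of Proposition \ref{regular}. Here $\delta w=0$, and $\delta\lambda=0$ by \eqref{cartier}. In both cases $\eta_f$ determines the extension $L_1/K$ together with $\delta$. Hence it determines $L=(\ker\delta)^{1/p}$ as an extension of $K$.
\end{proof}

\section{From primitives to Calabi--Yau threefolds}
In this section we show that all the cases left open by Theorem \ref{necessary} occur.

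\subsection{Characteristic $3$}
Let $\mathrm{Fl}$ be the five-dimensional variety of pairs $(u,\ell)$, where $\ell\subset\PP^3$ is a line and $u\in\ell$. Let $\CU_1\subset\CU_2$ be its tautological bundles. The expression $\sum_{j=0}^3v_j^3u_j$, for $v\in\CU_2$ and $u\in\CU_1$, defines a section of the rank two bundle
\[
\CV=F^*\CU_2^\vee\otimes\CU_1^\vee .
\]

\begin{proposition}\label{three}
Let $p=3$. The zero scheme $Y$ of this section is a Calabi--Yau threefold. The map $(u,\ell)\mapsto u$ is a flat fibration of $Y$ over the Fermat quartic, and all its fibres are triple lines.
\end{proposition}
\begin{proof}
Up to a permutation of the coordinates, every point of $\mathrm{Fl}$ lies in the chart where $u=(1,u_1,u_2,u_3)$ and $\ell$ is spanned by $u$ and $(0,1,v_2,v_3)$. There $Y$ is given by
\[
1+u_1^4+u_2^4+u_3^4=0,\qquad u_1+v_2^3u_2+v_3^3u_3=0 .
\]
The differentials of these equations are dependent only if $u_2=u_1v_2$ and $u_3=u_1v_3$. At such a point, multiplying the second equation by $u_1^3$ gives $u_1^4+u_2^4+u_3^4=0$, contrary to the first. So $Y$ is smooth of dimension three.

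We have $\det\CV=(\det\CU_2)^{-3}\otimes\CU_1^{-2}=\omega_{\mathrm{Fl}}^{-1}$. Thus $\omega_Y$ is trivial, and the Koszul resolution is
\[
0\lra\omega_{\mathrm{Fl}}\lra F^*\CU_2\otimes\CU_1\lra\CO_{\mathrm{Fl}}\lra\CO_Y\lra0 .
\]
The bundle $F^*\CU_2\otimes\CU_1$ restricts to $\CO(-1)^{\oplus2}$ on the fibres of $(u,\ell)\mapsto\ell$, so it has no cohomology. It follows that $h^j(\CO_Y)=1,0,0,1$ for $j=0,1,2,3$.

Over a point $u$ of the Fermat quartic $X$, the fibre of $Y$ is the curve $(\sum v_ju_j^{1/3})^3=0$ in the plane of lines through $u$. So $Y$ is a family of plane cubics in a $\PP^2$-bundle over $X$. Hence $f$ is flat and $f_*\CO_Y=\CO_X$.
\end{proof}

\subsection{Characteristic $2$}
Here we reverse the argument of the previous section.

\begin{proposition}\label{two}
Let $p=2$ and let $\eta$ be a strict primitive of level $2$, with conic bundle $P$. There are a Calabi--Yau threefold $Y$ and a finite flat purely inseparable morphism $Y\to P$ such that $f\colon Y\to X$ is a fibration with $\eta_f=\eta$. Moreover, $H^0(Y,\Omega^1_Y)\cong H^0(X,\CE)$.
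\end{proposition}
\begin{proof}
\emph{Step 1: The field.}
Fix a chart $P_x$ and write $\eta_\alpha=a\,dx+b\,dy$ and $h=a_y+b_x$. The chart is given by
\begin{equation}\label{conic}
\lambda^2=a_x+hw+b_yw^2 .
\end{equation}
Since $h$ is a unit, $dx,dy,d\lambda$ is a basis of $\Omega^1_{P_x}$. Define a regular derivation by
\begin{equation}\label{delta}
\delta x=1,\qquad\delta y=w,\qquad\delta\lambda=0 .
\end{equation}
We have $\delta a_x=a_{xy}w$, $\delta h=a_{xy}+b_{xy}w$ and $\delta b_y=b_{xy}$. Applying $\delta$ to \eqref{conic} therefore gives $h\,\delta w=0$. Hence $\delta^2=0$.

Put $L_1=k(P)$ and $L=(\ker\delta)^{1/2}$, so that $L_1=L^2(x)\subset L$. If $u\in L$ is algebraic over $K$, then $t=u^2\in L_1$ lies in $K$ and satisfies $t_x+wt_y=0$. So $t\in K^2$ and $u\in K$. Further, $dy=w\,dx$ in $\Omega^1_L$. Thus Lemma \ref{field} applies to $L$. Together with \eqref{cartier} it gives $C\eta_\alpha=\lambda\,dx$ and $C^2\eta_\alpha=0$.

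\emph{Step 2: The threefold.}
As before, identify the rational sections of $\xi$ with $L_1dx$. Every $s_\beta$ corresponds to $C\eta_\beta$, and $C^2\eta_\beta=0$ because $\eta_\beta-\eta_\alpha\in B_2$. By \eqref{cartier}, the derivation $d/dx'$ of $L_1$ over $L^2$ therefore satisfies the equations \eqref{delta} on any other chart $P_{x'}$, in terms of the functions on that chart. So these derivations generate a line subbundle $\CF\cong\xi^{-1}$ of $T_P$ that is closed under squaring.

Let $\pi\colon P\to Y'=P/\CF$ be the quotient and let $Y$ be the normalization of $P$ in $L$. Squaring identifies $\CO_Y$ with $\CO_{Y'}$, so $Y$ is smooth. It is finite over $P$, hence projective and flat over $P$. By Step 1, $f\colon Y\to X$ is a fibration. By \eqref{canonical} and \eqref{Pprops}, $\pi^*\omega_{Y'}$ is trivial, so $\omega_Y$ is numerically trivial.

\emph{Step 3: The closed regular $1$-forms on $Y$ are the global sections of $\xi$.}
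On $P_x$ we have $\CO_P=\CO_{Y'}\oplus\CO_{Y'}x$, because $\delta x=1$. As $P$ is smooth, the differential of the function $x^2$ on $Y'$ vanishes nowhere on this chart. Equivalently, $dx$ vanishes nowhere on the corresponding chart of $Y$.

We have $H^0(P,\Omega^1_P)=0$, since $P$ is a smooth $\PP^1$-fibration over $X$. So every regular $1$-form on $Y'$ lies in the kernel of $\Omega^1_{L^2}\to\Omega^1_{L_1}$, which is spanned by the differential of $x^2\in L^2$. Equivalently, every regular $1$-form on $Y$ is $u\,dx$ for some $u\in L$. A form $u\,dx$ is closed if and only if $u\in L_1$, and it is regular on the chart if and only if $u$ is. This proves the assertion.

\emph{Step 4: We have $H^0(Y,B_1)=0$.}
Suppose that $\theta$ is a non-zero section. By Step 3 it lies in $H^0(X,\CE)$. As $H^0(X,\Omega^1_X)=0$, we may scale it so that $\theta=C\eta_\alpha+\nu_\alpha$ with regular forms $\nu_\alpha$ on $U_\alpha$. Then $C\nu_\alpha=C\theta=0$ in $\Omega^1_L$, so $\nu_\alpha\in B_1(U_\alpha)$ by Lemma \ref{field}(2). Choose $\zeta_\alpha\in B_2(U_\alpha)$ with $C\zeta_\alpha=\nu_\alpha$. The forms $\eta_\alpha+\zeta_\alpha$ represent $\eta$, and their differences are killed by $C$. This contradicts the strictness of $\eta$.

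\emph{Step 5: Conclusion.}
By Step 4 and \eqref{Bseq}, Frobenius is injective on $H^1(Y,\CO_Y)$. The threefold $Y$ is universally homeomorphic to $P$, hence simply connected. So Frobenius is also nilpotent on $H^1(Y,\CO_Y)$, and this group vanishes. Since $\omega_Y$ is numerically trivial, Riemann--Roch gives $\chi(\CO_Y)=0$. Thus
\[
h^0(\omega_Y)=h^3(\CO_Y)=1+h^2(\CO_Y)\geq1 .
\]
It follows that $\omega_Y\cong\CO_Y$ and $h^2(\CO_Y)=0$. We have $\eta_f=\eta$ by Step 2. The last assertion follows from Step 3 and Proposition \ref{closed}(1).
\end{proof}

\section{The classification and the geometry of the threefolds}
We can now prove the results stated in the introduction.

\begin{theorem}\label{main}
A K3 surface $X$ is the base of a fibration on a Calabi--Yau threefold if and only if it is supersingular with $p^\sigma\leq4$. In this case $f\mapsto\eta_f$ is a bijection from the equivalence classes of such fibrations to the strict primitives of level $m$. There is one class if $p^\sigma\in\{3,4\}$, and the classes are parametrized by $k^\times$ if $p^\sigma=2$.
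\end{theorem}
\begin{proof}
The condition is necessary and the map is injective by Propositions \ref{closed} and \ref{regular} and Theorem \ref{necessary}. The strict primitives of level $m$ are described in Corollary \ref{count}. For $p=2$, each of them occurs by Proposition \ref{two}. For $p=3$, the Fermat quartic is a base by Proposition \ref{three}, and so it has Artin invariant $1$. By Theorem \ref{ogus} it is the only such surface.
\end{proof}

\begin{theorem}\label{geometry}
Every equivalence class contains a flat fibration $f\colon Y\to X$ all of whose fibres are multiple rational curves. The threefold $Y$ is simply connected, has $b_2=23$ and $b_3=0$, and does not lift to characteristic zero. If $p=2$, then $h^0(Y,\Omega^1_Y)=2-\sigma$.
\end{theorem}
\begin{proof}
We take the fibrations of Propositions \ref{three} and \ref{two}. For $p=2$, the threefold $Y$ is universally homeomorphic to $P$ over $X$. For $p=3$, the reduction of the Frobenius base change of $f$ is a $\PP^1$-bundle over a K3 surface. This gives the fundamental group and the Betti numbers, and shows that the fibres are irreducible with rational reduction. They are nowhere reduced, because $f$ is flat and $f^*\omega=0$.

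On a smooth projective lifting the canonical bundle would be trivial, since $H^1(Y,\CO_Y)=0$. Hodge theory would then give $b_3\geq2$, as in \cite{Hir99}.

Finally, let $p=2$. By Proposition \ref{two}, $h^0(Y,\Omega^1_Y)$ is $1$ if \eqref{extension} splits and $0$ otherwise. The extension class is $C\partial\omega$. It vanishes if and only if $\partial\omega\in I_1$, which by the proof of Proposition \ref{level} means $\sigma=1$.
\end{proof}

\begin{remark}
Van der Geer and Katsura asked whether a Calabi--Yau threefold can have non-zero regular $1$-forms \cite{GK03}. The case $p^\sigma=2$ gives simply connected examples. The Cartier operator is bijective on these forms, so they come from $2$-torsion in the Picard group. This is the mechanism familiar from classical Enriques surfaces and from Lang's Godeaux surfaces \cite{Lan81}.
\end{remark}

\begin{remark}
Our threefolds have the same Betti numbers as the pencils of supersingular K3 surfaces in \cite{Sch04} and \cite{Eke03}. We have not determined which of them are birational to such pencils once the map to $X$ is forgotten. We also note that Proposition \ref{regular} uses the smoothness of $X$, so Theorem \ref{main} makes no assertion about bases with rational double points.
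\end{remark}

\section*{Notation and list of symbols}
\begin{tabular}{ll}
$K$, $L$ & function fields of $X$ and $Y$\\
$L_1$, $\delta$, $w$ & the field $KL^p$, its derivation $d/dx$ over $L^p$, and $\delta y$\\
$Z$, $B_n$ & closed $1$-forms, and $1$-forms killed by $C^n$\\
$P$, $\xi$, $\CE$ & the $\PP^1$-fibration of Section \ref{P}, its bundle $\CO(1)$, and $g_*\xi$\\
$m$ & $1$ if $p=3$, and $2$ if $p=2$\\
$\eta_f$ & the strict primitive of level $m$ attached to $f$
\end{tabular}

\end{document}
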